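\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Asymptotic localization of energy in lattices\\
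of weakly coupled anharmonic oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Klein--Gordon lattice with a hard quartic potential and a weak coupling $\eps$ is studied in thermal equilibrium, in every dimension and uniformly in the volume. We prove that energy stays localized for times $\exp(|\log\eps|^\alpha)$. Any $\alpha<2$ is allowed if the oscillators have a positive linear frequency, and any $\alpha<3/2$ if they are purely quartic. The result also holds, with any $\alpha<2$, for the discrete nonlinear Schr\"odinger lattice and for rotors. This answers a question of De Roeck and Huveneers on the quartic chain, establishes the asymptotic localization in higher dimensions that they conjectured, and improves their time scales in dimension one. The proof combines a resonant normal form with a definition of resonant sites that the normal form dynamics preserves. We apply it to the Green--Kubo formula and to the high-temperature limit.
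\end{abstract}

\section{Introduction}

Our subject is the discrete Klein--Gordon (dKG) equation
\begin{equation}\label{dKG}
\ddot q_x+\mu q_x+q_x^3=\eps\sum_{y\sim x}(q_y-q_x),\qquad x\in\Lambda .
\end{equation}
Here $\Lambda\subset\Z^d$ is a finite rectangular box, $d\ge1$, the sum runs over the nearest neighbors of $x$ in $\Lambda$, $\mu\in[0,1]$, and $\eps>0$ is small. Together with (\ref{dKG}) we treat the discrete nonlinear Schr\"odinger (dNLS) equation for $\psi_x=(q_x+ip_x)/\sqrt2$, and the lattice of rotors, for which $q_x\in\R/2\pi\Z$. In the canonical variables $z_x=(q_x,p_x)$, all three Hamiltonians have the form
\begin{equation}\label{Ham}
H=\sum_{x\in\Lambda}e_x=H_0+\eps V,\qquad e_x=h_x+\eps V_x,\qquad h_x=h(z_x),
\end{equation}
with
\[
\begin{array}{lll}
\text{dKG:}& h=\frac12p^2+\frac\mu2q^2+\frac14q^4, & V_x=\frac14\sum_{y\sim x}(q_x-q_y)^2,\\[4pt]
\text{dNLS:}& h=\frac18(q^2+p^2)^2, & V_x=\frac14\sum_{y\sim x}|z_x-z_y|^2,\\[4pt]
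\text{rotors:}& h=\frac12p^2, & V_x=\sigma(1-\cos q_x)+\frac12\sum_{y\sim x}\bigl(1-\cos(q_x-q_y)\bigr),
\end{array}
\]
where $\sigma\ge0$ is fixed. The initial data are drawn from the Gibbs measure $\PP\propto e^{-H/T}dz$ at a fixed temperature $T>0$. This measure is invariant, and under it the total energy is proportional to $|\Lambda|$.

The substitution
\begin{equation}\label{scaling}
q=T^{1/4}\tilde q,\qquad t=T^{-1/4}\tilde t,\qquad \tilde\mu=T^{-1/2}\mu,\qquad \tilde\eps=T^{-1/2}\eps
\end{equation}
brings (\ref{dKG}) to temperature one. Hence weak-coupling results that are uniform in $\mu\in[0,1]$ also describe any fixed dKG lattice at high temperature.

We ask how long it takes for energy to move through the lattice. For harmonic oscillators the time is of order $\eps^{-1}$. The frequency of an anharmonic oscillator depends on its energy, so in a thermal state most neighbors are out of resonance, and transport should be much slower. However, resonant groups of sites have positive density. Inside such a group the energies and frequencies do change, so the group might travel and carry energy with it.

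De Roeck and Huveneers \cite{DH} showed that this does not happen at any finite order in $\eps$ for the one-dimensional rotor and dNLS chains. Energy remains localized for times $\eps^{-n}$, for every fixed $n$, a property they called \emph{asymptotic localization}. They conjectured that it holds on lattices of higher dimension. They also left open whether it holds for the chain (\ref{dKG}) with $\mu=0$, because their proof needs a coupling with finitely many harmonics in the angle variables. To our knowledge, both questions have remained open, and \cite{DH} is the strongest result of this kind for classical lattices without disorder.

We answer both questions affirmatively. For all three models, in every dimension, we prove that every linear combination of the local energies is nearly constant on the time scale
\begin{equation}\label{tstar}
t_*=\exp(L^\alpha),\qquad L=|\log\eps|,
\end{equation}
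with an explicit range of $\alpha>1$. This is longer than every power of $\eps^{-1}$, so the result is also new for the two chains of \cite{DH}.

We use the normal form method, as do Pelinovsky, Penati and Paleari \cite{PPP}. They replace the dKG lattice by a resonant normal form, whose terms of order $\eps^n$ have range $O(n)$ and obey bounds independent of the volume. They then control the true motion by integrating a residual in time. In their small-amplitude regime all oscillators have the same frequency, and the normal form is a dNLS equation with one additional integral. At thermal amplitudes the resonances depend on the state, and we show that the normal form has an approximate integral for every site.

To find these integrals we redistribute the energy within resonant groups, as in \cite{DH}. The groups must be defined so that the resonant motion does not change them. Our main new step is such a definition, through flags of resonances (Definition \ref{d.flag} and Lemma \ref{l.inv}). It uses only that the frequency increases with the action. In particular, it tolerates the infinite twist of the quartic oscillator at zero energy. A variance inequality then reduces all estimates to boxes of logarithmic size, which makes the dimension irrelevant. Three further tools are borrowed. Resonance widths that grow with the multiplicity are due to Nekhoroshev \cite{Nek}, and we normalize them by lattice volumes as P\"oschel does \cite{Pos}. Bounds on weighted projections that do not depend on the weights are known in numerical linear algebra \cite{BT,Ste}. Solving the homological equation with a time filter is common for quantum spin systems \cite{BDF,HW}.

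Several other results are related to ours. Nekhoroshev estimates for infinite lattices are available for states of finite total energy \cite{BG,BFG}. At positive energy density, averaging in the Gibbs norm was introduced in \cite{Car}. One extensive adiabatic invariant of the dKG chain at low temperature was constructed in \cite{CM,GPP}; it does not restrict transport in space. Asymptotic localization is known for lattices with quenched disorder \cite{DHP,Huv} and for certain quantum lattices \cite{DHq}. Recent surveys of thermalization in oscillator chains are \cite{BCM,GLM}.

In Section 2 we state the localization theorems and derive them from the existence of adiabatic invariants. In Section 3 we construct these invariants by the normal form method. Section 4 contains applications to heat transport.

\section{Localization of energy on long time scales}

We work throughout in one of two cases:
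\begin{itemize}
\item[(A)] the dKG lattice with arbitrary $\mu\in[0,1]$, and $1<\alpha<3/2$;
\item[(B)] the dKG lattice with a fixed $\mu\in(0,1]$, the dNLS lattice, or the rotors, and $1<\alpha<2$.
\end{itemize}
The positive constants $c,C$ and the threshold for ``small $\eps$'' may depend on $d,T,\sigma,\alpha$, and in case (B) on $\mu$. They never depend on $\Lambda$. Distances in $\Z^d$ are measured in the maximum norm, and $B(x,r)$ is the closed ball. The Poisson bracket is normalized by $\dot F=\{F,H\}$, and $F(t)$ is the value of $F$ along the solution.

\subsection{Preliminary estimates}

Let $\PP_0$ be the product measure obtained for $\eps=0$. Let $\Var_y$ be the variance under $\PP$ conditioned on all $z_x$ with $x\ne y$, and put
\[
\cV(F)=\sum_{y\in\Lambda}\EE\Var_yF .
\]

\begin{lemma}\label{l.gibbs}
For small $\eps$ the following hold.
\begin{itemize}
\item[(i)] $\EE e^{ch_x}\le C$ for all $x$.
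\item[(ii)] $\Var F\le2\cV(F)$ for all $F\in L^2(\PP)$.
\item[(iii)] If an event $\cB$ depends on at most $L^{5d}$ sites, then $\PP(\cB)\le C\PP_0(\cB)+e^{-cL^2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The momenta of the rotors and of the dKG lattice are Gaussian. Put $\xi_x=q_x$ for dKG and $\xi_x=z_x$ for dNLS, and let $M_n=\max_x\EE|\xi_x|^{2n}$. Integrating $|\xi_x|^{2n-2}\xi_x\cdot\nabla_{\xi_x}H$ by parts, we get
\[
\tfrac12M_{n+1}\le 2nTM_{n-1}+2d\eps M_n .
\]
Since $M_j\le M_{n+1}^{j/(n+1)}$ for $j\le n$, this gives $M_{n+1}^{1/(n+1)}\le C\sqrt n$. Hence $\EE e^{c|\xi_x|^4}\le C$.

(ii) We use a theorem of Wu \cite{Wu}. Consider a probability measure with finite second moments on a finite product of Polish metric spaces. Let $c_{xy}$ be the Lipschitz constant, in the Wasserstein distance $W_1$, of the conditional law of $z_x$ as a function of $z_y$. If the matrix $(c_{xy})$ has spectral radius $r_0<1$, then $(1-r_0)\Var F\le\cV(F)$.

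Our conditional laws satisfy a Poincar\'e inequality with a uniform constant. Indeed, they are bounded perturbations of uniformly log-concave laws, or of the product of a Gaussian and the uniform law on the circle. Let $f(z_x)$ be $1$-Lipschitz. The gradient in $z_y$ of its conditional mean is the conditional covariance of $f$ and $-T^{-1}\nabla_{z_y}H$. The latter function is $C\eps$-Lipschitz in $z_x$, and independent of $z_x$ unless $x\sim y$. Thus $c_{xy}\le C\eps\mathbf 1_{x\sim y}$ and $r_0\le\frac12$.

(iii) Let $\Gamma$ be the set of sites involved. By (i), all outer neighbors of $\Gamma$ have $h_y\le L^2$, except with probability $e^{-cL^2}$. Given such an exterior configuration, the law of $z_\Gamma$ has a density proportional to $e^{-\eps W/T}$ with respect to $\PP_0$, where $W\ge0$ collects the interactions involving $\Gamma$. We have $\eps W\le1$ on the set $\{\max_\Gamma h_x\le L^2\}$, which has $\PP_0$-measure at least $\frac12$. The density is therefore at most $2e^{1/T}$.
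\end{proof}

\subsection{Localization for the Hamiltonian dynamics}

For a profile $\ell:\Lambda\to\R$ we set
\[
H_\ell=\sum_{x\in\Lambda}\ell(x)e_x,\qquad
\cE(\ell)=\sum_{\{x,y\}:\,x\sim y}(\ell(x)-\ell(y))^2 .
\]
The next two theorems are our main results. The time $t_*$ is given by (\ref{tstar}).

\begin{theorem}\label{t.main}
In cases (A) and (B) there is $\eps_0>0$ such that, for every $\eps\in(0,\eps_0)$, every box $\Lambda$, every profile $\ell$ and every $t\in\R$,
\begin{equation}\label{main}
\EE\,|H_\ell(t)-H_\ell(0)|^2\le\Bigl(\eps^{1/50}+\frac{t^2}{t_*^2}\Bigr)\cE(\ell).
\end{equation}
\end{theorem}

\begin{theorem}\label{t.site}
In cases (A) and (B) there is $\eps_0>0$ such that, for every $\eps\in(0,\eps_0)$, every box $\Lambda$ and every $x\in\Lambda$,
\[
\PP\Bigl(\sup_{|t|\le t_*}|h_x(t)-h_x(0)|>\eps^{1/2}\Bigr)\le\eps^{1/50}.
\]
\end{theorem}

\begin{remark}
Only the gradient of $\ell$ enters (\ref{main}). For this reason the theorem controls transport over long distances, and not only the energies of single sites.
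\end{remark}

\begin{remark}
The quartic chain of \cite{DH} is case (A) with $d=1$ and $\mu=0$. The lattice of \cite{PPP} is case (B) with $d=1$ and $\mu=1$. We have not optimized the powers of $\eps$.
\end{remark}

Both theorems follow from the next proposition, which is proved in Section 3. We put $R=\lceil L^4\rceil$, and we label the orbits of one oscillator by the integral
\begin{equation}\label{defa}
a=h\ \ \text{(dKG)},\qquad a=\tfrac12(q^2+p^2)\ \ \text{(dNLS)},\qquad a=p\ \ \text{(rotors)}.
\end{equation}
In the last two models $h=a^2/2$.

\begin{proposition}\label{p.inv}
For small $\eps$ the following hold.
\begin{itemize}
\item[(i)] For every $\ell$ there is a $C^1$ function $U\in L^2(\PP)$ such that $U$ and the residual $G=\{H_\ell-U,H\}$ satisfy
\[
\cV(U)\le\eps^{1/48}\cE(\ell),\qquad \EE G^2\le t_*^{-4}\cE(\ell).
\]
\item[(ii)] For every $x$ there are $C^1$ functions $W_x$ and $\hat a_x$ such that
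\[
\PP(W_x\ne1)\le\eps^{1/48},\qquad \EE\{W_x,H\}^2+\EE\{W_x\hat a_x,H\}^2\le t_*^{-4},
\]
and $|\hat a_x-a_x|\le\eps^{3/4}$ whenever $h_y\le L^2$ for all $y\in\Lambda\cap B(x,2R)$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{t.main}]
We have $H_\ell(t)-H_\ell(0)=U(t)-U(0)+\int_0^tG(t')\,dt'$. By the invariance of $\PP$ and Lemma \ref{l.gibbs}(ii), the mean square of this quantity is at most $16\cV(U)+2t^2\EE G^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.site}]
Let $F=e^{ch_y/2}$, with $c$ from Lemma \ref{l.gibbs}(i). Then $\EE F+\EE|\{F,H\}|\le C$, and so $\EE\sup_{|t|\le t_*}F(t)\le Ct_*$. Since $\alpha<2$, outside an event of probability $\eps$ we have $h_y(t)\le L^2$ for all $|t|\le t_*$ and all $y\in\Lambda\cap B(x,2R)$.

By Markov's inequality, outside an event of probability $4/(\eps t_*)$, both $W_x$ and $W_x\hat a_x$ vary by at most $\eps$ on $[-t_*,t_*]$. If in addition $W_x(0)=1$, then
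\[
|\hat a_x(t)-\hat a_x(0)|\le\eps+\eps|\hat a_x(t)|\le C\eps L^2 .
\]
Thus $|a_x(t)-a_x(0)|\le3\eps^{3/4}$, and the claim follows from (\ref{defa}).
\end{proof}

\subsection{Localization with a conservative noise}

To obtain a diffusive bound for all times, we add a weak noise, as in \cite{BO,DH}. In the dKG and rotor lattices, let each momentum change sign at the jump times of an independent Poisson process of rate $\gamma>0$. The flips preserve $\PP$ and every $e_x$.

\begin{theorem}\label{t.noise}
For the dKG and rotor lattices with flips, under the assumptions of Theorem \ref{t.main} and for all $\gamma,t>0$,
\[
\EE\,|H_\ell(t)-H_\ell(0)|^2\le\Bigl(\eps^{1/50}(1+\gamma t)+\frac{t}{\gamma t_*^2}\Bigr)\cE(\ell).
\]
\end{theorem}

\begin{proof}
Let $\Theta_y$ be the flip of $p_y$, acting on functions. The generator is $\mathcal A+\gamma\cS$, where $\mathcal A=\{\cdot,H\}$ is skew-adjoint in $L^2(\PP)$ and $\cS=\sum_y(\Theta_y-1)$ is bounded and symmetric. Put
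\[
D(F)=-\EE(F\cS F)=\tfrac12\sum_y\EE(\Theta_yF-F)^2\le2\cV(F).
\]
We replace $U$ by its even part under $p\mapsto-p$. This replaces $G$ by its odd part and preserves the bounds of Proposition \ref{p.inv}(i). By Dynkin's formula,
\[
H_\ell(t)-H_\ell(0)=U(t)-U(0)-M_t+\int_0^tF(t')\,dt',\qquad F=G-\gamma\cS U,
\]
where $M_t$ is a martingale with $\EE M_t^2=2t\gamma D(U)$.

The $\Theta_y$ are commuting involutions, so $-\cS\ge2$ on odd functions. Therefore, for all $\psi\in L^2(\PP)$,
\[
\EE(F\psi)\le N_F\sqrt{\gamma D(\psi)},\qquad N_F=(2\gamma)^{-1/2}\|G\|_2+\sqrt{\gamma D(U)} .
\]
We now use the standard resolvent argument \cite{KLO}. For $\psi=(t^{-1}-\mathcal A-\gamma\cS)^{-1}F$ we have $t^{-1}\|\psi\|_2^2+\gamma D(\psi)=\EE(F\psi)\le N_F^2$. Dynkin's formula for $\psi$ then gives
\[
\Bigl\|\int_0^tF(t')\,dt'\Bigr\|_2\le3\|\psi\|_2+\sqrt{2t\gamma D(\psi)}\le5\sqrt t\,N_F .
\]
So the mean square in the theorem is at most $C(1+\gamma t)\cV(U)+Ct\gamma^{-1}\EE G^2$.
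\end{proof}

\section{Construction of adiabatic invariants with the normal form method}

This section proves Proposition \ref{p.inv}. Section 3.1 fixes the notation, and Section 3.2 treats a single oscillator. The normal form is built in Section 3.3, the resonant sites in Section 3.4, and the integrals of the normal form in Section 3.5. In Section 3.6 we return to the original variables.

\subsection{Some definitions}

\paragraph{Parameters:}
Fix $b>\alpha-1$, with $b<\frac12$ in case (A) and $b<1$ in case (B), and put
\[
s=\lceil L^b\rceil,\qquad \rho=(2d+1)s,\qquad K=\lceil L^2\rceil,\qquad \delta=\eps^{1/40},\qquad \tau=4eK/\delta .
\]
These are the order of the normal form, its range, the cutoff on harmonics, the resonance width and the averaging time. A quantity is \emph{negligible} if it is $O(\eps^{cs})$ for some $c>0$. For example, $e^{-cL^2}$ is negligible. A negligible quantity remains so after multiplication by $\eps^{-C}$, and it is smaller than any fixed power of $t_*^{-1}$.

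\paragraph{Small boxes:}
All constructions are made in an arbitrary box $\Gamma\subset\Lambda$, and $H$ denotes the Hamiltonian (\ref{Ham}) of that box. Estimates are needed only in the \emph{small boxes} $\Gamma_y=\Lambda\cap B(y,2R)$, which have at most $L^{5d}$ sites. The measure $\PP$ is always the Gibbs measure of $\Lambda$. For $j=1,2$ we set
\[
\cU_j=\{z:\ h_x\le jL^2\text{ for all }x\in\Gamma\}.
\]
An object attached to a site $x$ has \emph{range} $r$ if it is determined by the set $\Gamma\cap B(x,r)$ and by the variables and the values of $\ell$ on that set.

\paragraph{Angles and frequencies:}
Let $\varphi^t$ be the uncoupled flow. On each orbit of one oscillator it is a rotation $\theta\mapsto\theta+\omega t$ of an angle. For rotors, $\theta=q$ and $\omega=a$. For dNLS, $(q,p)=\sqrt{2a}\,(\cos\theta,-\sin\theta)$ and $\omega=a$. For dKG, the orbit of amplitude $A$ is
\begin{equation}\label{cn}
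q=A\,\mathsf c(\theta,m),\quad p=\omega\,\partial_\theta q,\quad
\omega=\frac{\pi\Omega}{2\mathsf K(m)},\quad \Omega^2=\mu+A^2,\quad m=\frac{A^2}{2\Omega^2}\in[0,\tfrac12].
\end{equation}
Here $\mathsf c(\theta,m)=\mathrm{cn}(2\mathsf K(m)\theta/\pi\,|\,m)$, and $\mathsf K$ is the complete elliptic integral. The poles of $\mathsf c$ satisfy $|\mathrm{Im}\,\theta|\ge\pi/2$, and $\mathsf c$ is analytic in $(\theta,m)$ near $\{|\mathrm{Im}\,\theta|\le1\}\times[0,\frac12]$. The period is
\[
\frac{2\pi}{\omega}=\int_0^{2\pi}\Bigl(\mu+\tfrac12A^2(1+\sin^2\phi)\Bigr)^{-1/2}d\phi ,
\]
and $dh/d(A^2)=\Omega^2/2$. It follows that, uniformly in $\mu$,
\begin{equation}\label{twist}
\omega\asymp\Omega,\qquad d\omega/dh\asymp\omega^{-3}.
\end{equation}
In all three models the frequencies $\omega_x$ are independent under $\PP_0$ and have a bounded density. For dKG this holds because $dq\,dp=\omega^{-1}dh\,d\theta$, so that the density is comparable to $\omega^2e^{-h/T}$.

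\paragraph{Resonances:}
The support of a subspace of $\R^\Gamma$ is the union of the supports of its vectors.

\begin{definition}
A vector $k\in\Z^\Gamma\setminus\{0\}$ is \emph{admissible} if $|k|_1\le K$ and $\supp k$ has at most $\rho$ sites and diameter at most $\rho$. It is \emph{resonant} at $z$ if it is admissible and $|k\cdot\omega(z)|\le\delta/4$. A subspace is admissible if it is spanned by admissible vectors.
\end{definition}

In a small box the number of admissible vectors is at most
\begin{equation}\label{count}
\bigl((2K+1)|\Gamma|\bigr)^\rho=e^{O(s\log L)}=\eps^{-o(1)}.
\end{equation}

\subsection{The uncoupled flow}

Action--angle variables are singular at zero energy, so we estimate in the variables $(q,p)$. For $E\ge1$, let $\cO_E$ be the set of complex points obtained from the real orbits with $h\le E$ by allowing $|\mathrm{Im}\,\theta|\le1$. It is invariant under $\varphi^t$ for real $t$. Let $\cD_r$ be its complex $r$-neighborhood in the maximum norm. On $\cD_1^\Gamma$ the functions $h_x,a_x,V_x$ are bounded by $CE$.

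\begin{lemma}\label{l.flow}
Let $t_0\ge1$ and $r=cE^{-2}t_0^{-3}$ with $c$ small. For real $|t|\le t_0$, the map $\varphi^t$ is holomorphic from $\cD_r$ to $\cD_1$.
\end{lemma}

\begin{proof}
For rotors and dNLS the flow is a shift or a rotation by the angle $ta(z)$, and the claim is immediate. For dKG we first show that
\begin{equation}\label{lin}
\|D\varphi^t\|\le B_0:=CE^{1/2}t_0\qquad\text{on }\cO_E,\quad |t|\le t_0 .
\end{equation}
The linearized equation is $\ddot y=-(\mu+3q^2)y$, and its coefficient is $O(\Omega^2)$. If $\Omega\le1/t_0$, then Gronwall's inequality for $(y,t_0\dot y)$ gives (\ref{lin}).

If $\Omega>1/t_0$, we may assume $A>0$ by continuity. Differentiating the solution $q(t)=A\mathsf c(\theta+\omega t,m)$ gives two solutions $y_1=A^{-1}\partial_\theta q$ and $y_2=\partial_Aq$ of the linearized equation. Since $A\partial_Am=O(1)$ and $A\partial_A\omega=O(\Omega)$, both satisfy $|y|+|\dot y|/\Omega\le C(1+\Omega|t|)$. Their Wronskian is $(A\omega)^{-1}dh/dA=\Omega^2/\omega\asymp\Omega$. Hence
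\[
\|D\varphi^t\|\le C(1+\Omega|t|)\max(\Omega,\Omega^{-1}),
\]
which gives (\ref{lin}) because $\Omega^2\le CE^{1/2}$.

Now let $w(t)$ be the deviation of a solution from an orbit in $\cO_E$, with $|w(0)|<r$. As long as $|w|\le1$, Duhamel's formula gives $|w(t)|\le B_0r+Ct_0B_0E^{1/4}\sup|w|^2$. By the choice of $r$ and continuity, $|w(t)|\le2B_0r<1$ for $|t|\le t_0$.
\end{proof}

\subsection{Resonant normal form transformation}

In the next statement, $\cN=\sum_x\cN_x$ is the normal form Hamiltonian. The functions $\hat e_x$ and $\hat a_x$ are finite-range approximations of $\cN_x$ and $a_x$, expressed in the original variables.

\begin{proposition}\label{p.nf}
In every box $\Gamma$ there are smooth functions $\cN_x,\hat e_x,\hat a_x$ of range $\rho$ such that
\begin{equation}\label{sum}
\sum_{x\in\Gamma}\hat e_x=H .
\end{equation}
If $\Gamma$ is a small box and $\eps$ is small, they have the following properties.
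\begin{itemize}
\item[(i)] These functions and their gradients have norms at most $\eps^{-C}$ in $L^{12}(\PP)$. On $\cU_2$ the functions are bounded by $CL^2$, their gradients by $\eps^{-1}$, and $|\hat e_x-e_x|+|\hat a_x-a_x|\le\eps^{3/4}$.
\item[(ii)] There is an injective symplectic map $\Phi:\cU_1\to\cU_2$ with $|H_0\circ\Phi-H_0|\le1$, such that $\hat e_x-\cN_x\circ\Phi$ and $\hat a_x-a_x\circ\Phi$ are negligible on $\cU_1$ together with their gradients.
\item[(iii)] At each $z\in\cU_2$, the vector $\nabla_\theta\cN_x$ lies within $e^{-L^2/3}$ of the span of the vectors that are resonant at $z$ and supported in $B(x,\rho)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the formal series.} Let $g$ be the $K$-fold convolution of the uniform probability density on $[-4e/\delta,4e/\delta]$. It is supported in $[-\tau,\tau]$, and its Fourier transform satisfies
\begin{equation}\label{filter}
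|\hat g(\xi)|\le e^{-K}\qquad\text{for }|\xi|\ge\delta/4 .
\end{equation}
Define
\[
\cR F=\int g(t)\,F\circ\varphi^t\,dt,\qquad
\mathcal GF=-\int g(t)\int_0^tF\circ\varphi^u\,du\,dt .
\]
Then $\{H_0,\mathcal GF\}=\cR F-F$. Let $\zeta$ be a formal parameter, $\chi=\sum_{n=1}^s\zeta^n\chi_n$, and $\cL=\{\cdot,\chi\}$. Let $F_n$ be the coefficient of $\zeta^n$ in
\begin{equation}\label{Fn}
\zeta e^{\cL}V+\sum_{j\ge2}\frac{\cL^jH_0}{j!}.
\end{equation}
It involves only $\chi_1,\dots,\chi_{n-1}$, so we can define $\chi_n=\mathcal GF_n$ recursively. This gives
\begin{equation}\label{conj}
e^{\cL}(H_0+\zeta V)=H_0+\sum_{n=1}^s\zeta^n\cR F_n+O(\zeta^{s+1}).
\end{equation}

\emph{Step 2: trees.} In (\ref{Fn}), replace each innermost bracket $\{H_0,\chi_i\}$ by $\cR F_i-F_i$. Since $\varphi^t$ is symplectic, composition with it can be moved inside all brackets. By induction, $F_n$, $\cR F_n$ and $\chi_n$ are then integrals of nested brackets of $n$ \emph{leaves} $V\circ\varphi^{t_1},\dots,V\circ\varphi^{t_n}$ with $|t_i|\le n\tau$. The integrals are taken against signed measures on bracketings and times that do not depend on $\Gamma$.

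Let $m_n$ be the total variation of the measure for $F_n$. The measures for $\cR F_n$, $\chi_n$ and $\cR F_n-F_n$ have total variation at most $\tau m_n$. By (\ref{Fn}), the series $y=\tau^2\sum m_n\zeta^n$ is dominated coefficientwise by $\tau^2\zeta e^y+e^y-1-y$. The equation $y=\xi e^y+e^y-1-y$ has a solution that is analytic at $\xi=0$ and vanishes there. Hence $\tau^2m_n\le(C\tau^2)^n$.

Let $F_{n,x}$ be obtained from $F_n$ by replacing $V$ with $V_x$ in the first leaf, and put
\[
\cN_x=h_x+\sum_{n=1}^s\zeta^n\cR F_{n,x},\qquad
\hat e_x=\bigl[e^{-\cL}\cN_x\bigr]_{\le s},\qquad
\hat a_x=\bigl[e^{-\cL}a_x\bigr]_{\le s},
\]
where $[\,\cdot\,]_{\le s}$ is truncation at order $\zeta^s$. The functions in the proposition are the values at $\zeta=\eps$. Identity (\ref{sum}) follows from (\ref{conj}). The coefficients of $\zeta^n$ in $\hat e_x$ and $\hat a_x$ have a representation of the same kind, possibly with one extra leaf $h_x$ or $a_x$. Their measures are dominated by the coefficients of $(1+y)e^y$, hence by $(C\tau^2)^n$.

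Expand $V=\sum_wV_w$ in every leaf, and call the resulting nested brackets \emph{trees}. The flow $\varphi^t$ acts site by site, and functions of disjoint sets of sites have zero bracket. A nonzero tree of order $n$ therefore depends on at most $(2d+1)n$ sites, which form a set of diameter at most $2n$. This proves the claim on the range.

\emph{Step 3: bounds.} Let $\Gamma$ be a small box, and apply Lemma \ref{l.flow} with $t_0=s\tau$. Each leaf is bounded by $CE$ on $\cD_r^\Gamma$. By Cauchy's estimate, each bracket costs a factor $C|\Gamma|(s/r)^2$ and a loss $r/(2s)$ of radius. So for $1\le n\le s$, the coefficients of $\zeta^n$ in $\chi,\cN_x,\hat e_x,\hat a_x$ are bounded on $\cD_{r/2}^\Gamma$ by $M_E^n$, where
\begin{equation}\label{ME}
M_E=(LE)^C\eps^{-1/5}.
\end{equation}
The power of $\eps$ comes from $\tau^2r^{-2}\le(LE)^C\delta^{-8}$. The bound $M_E^n$ also holds for the sum and integral of the supremum norms of all trees in $F_{n,x}$.

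Taking $E=2L^2$ gives the bounds on $\cU_2$ in (i). For the moments, take $E=1+\max_\Gamma h_x$ at each real point. Lemma \ref{l.gibbs}(i) gives $\|E\|_p\le Cp|\Gamma|$, so $\|M_E^n\|_{24}\le(L^C\eps^{-1/5})^n$ for $n\le s$. A gradient costs one more factor $C/r$. This proves (i).

\emph{Step 4: the transformation.} From now on $E=2L^2$, so that $M_E\le\eps^{-1/4}$ and $r=\eps^{3/40+o(1)}$. For complex $|\zeta|\le\eps^{1/2}$ we have $|\chi|\le2\eps^{1/4}$ on $\cD_{r/2}^\Gamma$. The Hamiltonian vector field of $\chi$ is then at most $\eps^{1/6}\ll r$ on $\cD_{r/3}^\Gamma$. Its flow at time $-1$, denoted by $\Phi_\zeta$, is defined on $\cD_{r/4}^\Gamma$, is holomorphic in $(\zeta,z)$, and moves points by at most $\eps^{1/6}$.

The Taylor polynomials of degree $s$ in $\zeta$ of $\cN_x\circ\Phi_\zeta$ and $a_x\circ\Phi_\zeta$ are $\hat e_x$ and $\hat a_x$. By Cauchy's estimate in $\zeta$, the remainders at $\zeta=\eps$ are $O(L^2\eps^{s/2})$. Cauchy's estimate in $z$ bounds their gradients. Thus (ii) holds with $\Phi=\Phi_\eps$.

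\emph{Step 5: harmonics.} Let $F$ be a tree in $F_{n,x}$. On the torus through $z$ we have $F=\sum_kc_ke^{ik\cdot\theta}$, where $k$ is supported on the sites of the tree and $|c_k|\le e^{-|k|_1}\sup|F|$. Hence
\[
\nabla_\theta\cR F=\sum_kik\,\hat g(k\cdot\omega)\,c_ke^{ik\cdot\theta}.
\]
A nonzero $k$ in this sum that is not resonant has $|k|_1>K$ or $|k\cdot\omega|>\delta/4$. By (\ref{filter}), such terms contribute at most $C^\rho e^{-K/2}\sup|F|$. We take real parts and sum over trees, using $\sum_{n\ge1}(\eps M_E)^n\le1$ and $\rho=o(L)$. This gives (iii).
\end{proof}

\subsection{The set of resonant sites}

By Proposition \ref{p.nf}(iii), the normal form moves the actions essentially along resonant vectors only. We now define a set of sites that contains the supports of these vectors and is not changed by such motions.

We use regularized actions $I_x=\cI(a_x)$ and a frequency map $\varpi:\R\to\R$. For dNLS and rotors, both $\cI$ and $\varpi$ are the identity. For dKG we put
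\[
\cI(h)=\int_0^h\frac{dh'}{\max(\omega(h'),\delta/4)},
\]
with $\omega(h')=\omega(0)$ for $h'<0$. We define $\varpi(\cI(h))=\omega(h)$ for $0\le h\le2L^2$, and we continue $\varpi$ with slope one on both sides.

In all models $\varpi$ is an increasing homeomorphism of $\R$, and $\varpi(I_x)=\omega_x$ on $\cU_2$. We apply $\cI$ and $\varpi$ to vectors componentwise. Three facts follow from (\ref{twist}). First, $\cI'$ and its Lipschitz constant are at most $\eps^{-C}$. Second, in case (B) all difference quotients of $\varpi$ lie in $[L^{-2},L]$. Third,
\begin{equation}\label{holder}
|I-I'|_\infty\le2\eps\quad\Longrightarrow\quad K|\varpi(I)-\varpi(I')|_\infty\le\delta/4 .
\end{equation}
For dKG the last fact holds because $|d(\omega^4)/dI|\le CL$ for $0\le h\le2L^2$.

Let $P\subset\R^\Gamma$ be a subspace and $I\in\R^\Gamma$. The function $J\mapsto\sum_x\int_0^{J_x}\varpi$ is strictly convex and coercive, so it has a unique minimizer $J$ on the plane $I+P$. We put $\nu_P(I)=\varpi(J)$. Then
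\begin{equation}\label{nu}
\nu_P(I)\perp P,\qquad \nu_P(I+v)=\nu_P(I)\quad(v\in P),\qquad \nu_{\{0\}}(I)=\varpi(I).
\end{equation}
On any set of sites containing $\supp P$, the components of $\nu_P(I)$ depend only on the components of $I$ in that set. We write $P+k$ for $P+\R k$.

\begin{lemma}\label{l.width}
One can assign a width $\delta(P)$ to each admissible subspace of dimension at most $s$, with $\delta(\{0\})=\delta$ and $\delta\le\delta(P)\le\delta_*=\delta\eps^{-o(1)}$, so that the following holds. If $\dim P<s$ and $k\notin P$ is admissible, then $\delta(P+k)\ge2\delta(P)$, and for every $I$
\begin{equation}\label{step}
|k\cdot\nu_P(I)|\le\delta(P)\quad\Longrightarrow\quad K|\nu_{P+k}(I)-\nu_P(I)|_\infty\le\tfrac14\delta(P+k).
\end{equation}
The width of $P$ does not depend on the box that contains its support.
\end{lemma}

\begin{proof}
Let $v\in P+k$ be the difference of the two minimizers, and let $w=\nu_{P+k}-\nu_P$. Since $\varpi$ is increasing, $w=Dv$ for a diagonal matrix $D$ whose entries are positive difference quotients of $\varpi$.

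\emph{Case (A).} Let $j=\dim P$. Let $X$ be the integer matrix whose rows are an admissible basis of $P$, followed by $k$. By (\ref{nu}), $Xw=(0,\dots,0,-k\cdot\nu_P)^\top$. Since $v$ is in the range of $X^\top$, we have $w=DX^\top(XDX^\top)^{-1}Xw$. Fix a site $x$, and let $\tilde X$ be $X$ with its last row replaced by the unit vector at $x$. Cramer's rule and the Cauchy--Binet formula give
\[
w_x=-(k\cdot\nu_P)\,\frac{\det(XD\tilde X^\top)}{\det(XDX^\top)}
=-(k\cdot\nu_P)\,\frac{\sum_\beta D_\beta\det X_\beta\det\tilde X_\beta}{\sum_\beta D_\beta(\det X_\beta)^2}.
\]
Here $\beta$ runs over the sets of $j+1$ columns, and $D_\beta=\prod_{y\in\beta}D_{yy}>0$. Each $\det X_\beta$ is an integer, so $|\det X_\beta|\le(\det X_\beta)^2$. Hadamard's inequality gives $|\det\tilde X_\beta|\le K^j$. Hence $|w|_\infty\le K^{s-1}|k\cdot\nu_P|$, whatever $D$ is. We take
\[
\delta(P)=\delta\,(4K^s)^{\dim P},\qquad \delta_*=\delta\,(4K^s)^s .
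\]
Since $b<\frac12$, we have $(4K^s)^s=\eps^{-o(1)}$.

\emph{Case (B).} Let $\lambda\le K$ be the Euclidean distance from $k$ to $P$. Write $v=tk+v'$ with $v'\in P$, so that $|t|\le|v|_2/\lambda$. By (\ref{nu}),
\[
L^{-2}|v|_2^2\le v\cdot w=-t\,k\cdot\nu_P .
\]
Therefore $|w|_\infty\le L|v|_2\le L^3|k\cdot\nu_P|/\lambda$. Let $\vol P\ge1$ be the covolume of the lattice $P\cap\Z^\Gamma$ in $P$, with $\vol\{0\}=1$. Then $\vol(P+k)\le\lambda\vol P$. We take
\[
\delta(P)=\delta\,\frac{(4KL^3)^{\dim P}}{\vol P},\qquad \delta_*=\delta\,(4KL^3)^s .
\]
This gives $\delta(P+k)/\delta(P)\ge4KL^3/\lambda\ge2$, and (\ref{step}) follows. Since $b<1$, we have $(4KL^3)^s=\eps^{-o(1)}$.
\end{proof}

\begin{definition}\label{d.flag}
A \emph{flag} at $I$ is a sequence of linearly independent admissible vectors $k_1,\dots,k_j$, with $1\le j\le s$, whose spans $P_0=\{0\}$ and $P_i=P_{i-1}+k_i$ satisfy
\begin{equation}\label{flag}
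|k_i\cdot\nu_{P_{i-1}}(I)|\le\delta(P_{i-1})\quad(1\le i\le j),\qquad \diam\supp P_j\le j\rho .
\end{equation}
The set $S(I)$ of \emph{resonant sites} is the union of $\supp P_j$ over all flags at $I$. We call $I$ \emph{sparse} if there are no $s$ linearly independent admissible vectors with $|k\cdot\varpi(I)|\le2\delta_*$.
\end{definition}

The condition $x\in S(I)$ is closed in $I$ and has range $s\rho$.

\begin{lemma}\label{l.inv}
Let $k$ be admissible.
\begin{itemize}
\item[(i)] If $|k\cdot\varpi(I)|\le\delta$, then $\supp k\subset S(I)$. If no admissible vector satisfies this inequality, then $S(I)$ is empty.
\item[(ii)] If $I$ is sparse, then every flag at $I$ has length less than $s$, and $|S(I)|\le s\rho$.
\item[(iii)] Let $I$ and $I'\in I+\R k$ be sparse, with $|k\cdot\varpi(I)|\le\delta/2$ and $|k\cdot\varpi(I')|\le\delta/2$. Then $S(I)=S(I')$.
\end{itemize}
\end{lemma}

\begin{proof}
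(i) Such a vector is a flag of length one, and every flag begins with such a vector.

(ii) Along a flag the widths at least double at each step. Summing (\ref{step}), we get
\begin{equation}\label{drift}
K|\nu_{P_i}(I)-\varpi(I)|_\infty\le\tfrac12\delta(P_i),\qquad 0\le i\le j .
\end{equation}
Hence every member $k_i$ of every flag satisfies $|k_i\cdot\varpi(I)|\le2\delta_*$. If $I$ is sparse, all these vectors together span a space of dimension less than $s$. Its support is $S(I)$, and it has a basis of vectors with at most $\rho$ sites each.

(iii) By symmetry it suffices to show that $S(I)\subset S(I')$. Take a flag $k_1,\dots,k_j$ at $I$; by (ii), $j<s$. If $\supp k$ is disjoint from $\supp P_j$, then the conditions (\ref{flag}) are the same at $I$ and at $I'$, so $\supp P_j\subset S(I')$.

Suppose that the supports meet. We put $k$ in front of the flag. If $k\in P_j$, we also delete $k_{i_0}$, where $i_0$ is the first index with $k\in P_{i_0}$; note that $P_{i_0-1}+k=P_{i_0}$. If $k\notin P_j$, we set $i_0=j+1$. The new sequence is linearly independent, has length at most $s$, and spans $P_j+k$. It satisfies the diameter condition: either its length and span are unchanged, or its length grows by one and the diameter by at most $\rho$.

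We check the other conditions, first at $I$. For $i<i_0$, the vectors that now precede $k_i$ span $P_{i-1}+k$. By (\ref{drift}),
\[
|k\cdot\nu_{P_{i-1}}|\le\tfrac12\delta+\tfrac12\delta(P_{i-1})\le\delta(P_{i-1}).
\]
So (\ref{step}) applies to $P_{i-1}$ and $k$, and it gives
\[
|k_i\cdot\nu_{P_{i-1}+k}|\le\delta(P_{i-1})+\tfrac14\delta(P_{i-1}+k)\le\delta(P_{i-1}+k).
\]
For $i>i_0$, the preceding vectors still span $P_{i-1}$, and the condition is the original one.

Each of these conditions involves $\nu_Q$ for a subspace $Q$ that contains $k$. By (\ref{nu}), they all hold at $I'$ as well. The only remaining condition is $|k\cdot\varpi(I')|\le\delta$, which is assumed. Thus the new sequence is a flag at $I'$, and its support contains $\supp P_j$.
\end{proof}

Let $\cB_j$ be the set of points $z$ for which there are $j$ linearly independent admissible vectors with $|k\cdot\omega(z)|\le3\delta_*$. We call $z$ \emph{regular} if
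\[
z\in\cU_2\setminus\cB_s\qquad\text{and}\qquad |p_x|\ge e^{-L^2/10}\ \text{ for all }x\in\Gamma .
\]

\begin{lemma}\label{l.prob}
Let $\Gamma$ be a small box. Outside an event of negligible $\PP$-probability, $z\in\cU_1$ and $\Phi(z)$ is regular. Outside an event of probability $C\eps^{1/45}$, we also have $\Phi(z)\notin\cB_1$.
\end{lemma}

\begin{proof}
Any $j$ independent integer vectors have a $j\times j$ minor of modulus at least one. We integrate over the corresponding $j$ frequencies with the others fixed. This shows that the $j$ inequalities hold with $\PP_0$-probability at most $(C\delta_*)^j$. By (\ref{count}),
\[
\PP_0(\cB_j)\le\bigl(\delta\eps^{-o(1)}\bigr)^j\le\eps^{j/45}.
\]
Also $\PP_0(|p_x|<e^{-L^2/10})\le Ce^{-L^2/10}$. The map $\Phi$ is injective, preserves volume, and changes $H_0$ by at most one. So $\PP_0(\Phi^{-1}\cB)\le e^{1/T}\PP_0(\cB)$ for every $\cB$. The claim now follows from Lemma \ref{l.gibbs}(i) and (iii).
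\end{proof}

\subsection{Approximate integrals of the normal form}

We now make the profile $\ell$ constant near each group of resonant sites. Given $I$, consider the smallest equivalence relation on $\Gamma$ under which, for each $w\in S(I)$, all sites of $\Gamma\cap B(w,3\rho)$ are equivalent. If the class of $x$ has diameter at most $6s\rho^2$, let $\pi_x(I)$ be its first site in lexicographic order. Otherwise let $\pi_x(I)=x$. The site $\pi_x(I)$ is determined by the part of $S(I)$ within distance $6s\rho^2+3\rho$ of $x$. If $I$ is sparse, then the first alternative holds for every $x$, by Lemma \ref{l.inv}(ii).

Let $\eta_x$, $x\in\Gamma$, be independent auxiliary variables with a fixed smooth density supported in $[-1,1]$, and let $\langle\cdot\rangle$ denote the average over them. Put
\[
f_x(I)=\bigl\langle\ell(\pi_x(I+\eps\eta))\bigr\rangle,\qquad
w_x(I)=\bigl\langle\mathbf 1\{x\notin S(I+\eps\eta)\}\bigr\rangle .
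\]
These functions are smooth and have range $O(L^3)$. If $|\ell|\le1$, their partial derivatives of order $j\le2$ are $O(\eps^{-j})$.

\begin{lemma}\label{l.cons}
Let $\Gamma$ be a small box and $|\ell|\le1$. At regular points, the functions
\[
Y=\sum_{x\in\Gamma}f_x(I)\,\cN_x,\qquad w_x(I),\qquad w_x(I)\,a_x
\]
have negligible Poisson brackets with $\cN$.
\end{lemma}

\begin{proof}
Fix a regular point $z$, with actions $I$, and a vector $k$ that is resonant at $z$. By (\ref{holder}), every $I'$ with $|I'-I|_\infty\le2\eps$ is sparse and satisfies $|k\cdot\varpi(I')|\le\delta/2$. By Lemma \ref{l.inv}, in this cube the set $S(I')$ contains $\supp k$ and is constant along lines parallel to $k$. Consequently,
\begin{equation}\label{flat}
k\cdot\nabla f_x(I)=k\cdot\nabla w_x(I)=0\qquad\text{for all }x .
\end{equation}

We have $\{I_y,\cN\}=-c_y\,\partial_{\theta_y}\cN$ with $0\le c_y\le1$. Here $c_y=1$, except at dKG sites with $\omega_y<\delta/4$, and at such a site the unit vector is itself resonant. By Proposition \ref{p.nf}(iii), the vector $(\{I_y,\cN\})_y$ is therefore a combination of resonant vectors plus a negligible error. By (\ref{flat}), the brackets $\{f_x(I),\cN\}$ and $\{w_x(I),\cN\}$ are negligible.

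If $x$ belongs to the support of a resonant vector, then $w_x(I)=0$. If it does not, then $\partial_{\theta_x}\cN$ is negligible, and so is $\{a_x,\cN\}$. This proves the claim for $w_xa_x$.

Up to a negligible error, we now have
\[
\{Y,\cN\}=\tfrac12\sum_{x,y}(f_x-f_y)\{\cN_x,\cN_y\},
\]
and only pairs with $|x-y|\le2\rho$ contribute. Suppose that some resonant vector is supported in $B(x,\rho)$ or in $B(y,\rho)$. Then $x$ and $y$ are both within $3\rho$ of a site of its support. They are thus equivalent for every $I'$ in the cube, and $f_x=f_y$.

Otherwise, $\nabla_\theta\cN_x$ and $\nabla_\theta\cN_y$ are at most $e^{-L^2/3}$. For a site $u$, let $v_1,v_2,v_3\in\R^2$ be the gradients of $\cN_x,\cN_y,a_u$ with respect to $z_u$. Any three vectors in the plane satisfy
\[
|v_1\wedge v_2|\,|v_3|\le|v_2\wedge v_3|\,|v_1|+|v_3\wedge v_1|\,|v_2| .
\]
The wedge products on the right are the brackets of $a_u$ with $\cN_y$ and $\cN_x$, so they are $O(Le^{-L^2/3})$. Moreover, $|v_1|,|v_2|\le\eps^{-1}$ and $|v_3|\ge\min(1,|p_u|)\ge e^{-L^2/10}$. Hence $v_1\wedge v_2$ is negligible. Summing over $u$ shows that $\{\cN_x,\cN_y\}$ is negligible.
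\end{proof}

\subsection{Adiabatic invariants of the lattice}

\begin{proof}[Proof of Proposition \ref{p.inv}]
In any box $\Gamma$, put $\hat I_x=\cI(\hat a_x)$ and
\[
U_\Gamma=\sum_{x\in\Gamma}\bigl(\ell(x)e_x-f_x(\hat I)\hat e_x\bigr),\qquad
G_\Gamma=\sum_{x\in\Gamma}\{f_x(\hat I)\hat e_x,H\},\qquad W_x=w_x(\hat I).
\]
Then $G_\Gamma=\{H_\ell-U_\Gamma,H\}$. For small $\eps$, all summands have range $R$. So do $W_x$, $W_x\hat a_x$ and their brackets with $H$. Both $U_\Gamma$ and $G_\Gamma$ are linear in $\ell$, and by (\ref{sum}) they vanish when $\ell$ is constant. We take $U=U_\Lambda$ and $G=G_\Lambda$.

\emph{Step 1: the residual in a small box.} Let $\Gamma$ be a small box and $|\ell|\le1$. Each function in Lemma \ref{l.cons} has the form $\Psi\bigl((a_y),(\cN_y)\bigr)$. The gradient of $\Psi(\xi)$ and its local Lipschitz constant are at most $\eps^{-C}(1+|\xi|)$. Let $\hat\Psi=\Psi\bigl((\hat a_y),(\hat e_y)\bigr)$.

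By (\ref{sum}) and Proposition \ref{p.nf}(ii), the difference $H-\cN\circ\Phi$ and its gradient are negligible on $\cU_1$. Since $\Phi$ is symplectic, the chain rule shows that
\[
\{\hat\Psi,H\}-\bigl\{\Psi\bigl((a_y),(\cN_y)\bigr),\cN\bigr\}\circ\Phi
\]
is negligible on $\cU_1$. By Lemmas \ref{l.prob} and \ref{l.cons}, $\{\hat\Psi,H\}$ is negligible outside an event of negligible probability. By Proposition \ref{p.nf}(i), its norm in $L^4(\PP)$ is at most $\eps^{-C}$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{Gsmall}
\EE G_\Gamma^2+\EE\{W_x,H\}^2+\EE\{W_x\hat a_x,H\}^2\le C\eps^{cs}.
\end{equation}

\emph{Step 2: the correction in a small box.} Let $z\in\cU_1$ and $\Phi(z)\notin\cB_1$. The vector $\hat I(z)$ is within $\eps$ of $I(\Phi(z))$. By (\ref{holder}) and Lemma \ref{l.inv}(i), the set $S(\hat I+\eps\eta)$ is empty for all $\eta$. Hence $W_x=1$, $f_x=\ell(x)$, and $|U_\Gamma|\le|\Gamma|\eps^{3/4}$. On the rest of $\cU_1$ we have $|U_\Gamma|\le L^C$. The complement of $\cU_1$ contributes negligibly to $\EE U_\Gamma^2$, as in Step 1. By Lemma \ref{l.prob},
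\begin{equation}\label{Usmall}
\PP(W_x\ne1)\le C\eps^{1/45},\qquad \EE U_\Gamma^2\le L^C\eps^{1/45}.
\end{equation}
The functions $W_x$, $\hat a_x$ and the two brackets in part (ii) are the same for $\Lambda$ and for $\Gamma_x$. So part (ii) follows from (\ref{Gsmall}), (\ref{Usmall}) and Proposition \ref{p.nf}(i).

\emph{Step 3: the whole lattice.} Let $\ell$ be arbitrary and fix $y\in\Lambda$. The summands of $U$ and $U_{\Gamma_y}$ with $|x-y|\le R$ coincide. The other summands of either sum do not depend on $z_y$. Hence
\[
\EE\Var_yU=\EE\Var_yU_{\Gamma_y}\le\EE U_{\Gamma_y}^2,
\]
and the same holds for $G$. Put $o_y=\max_{x\in\Gamma_y}|\ell(x)-\ell(y)|$. If $o_y=0$, then $U_{\Gamma_y}=G_{\Gamma_y}=0$. Otherwise we apply (\ref{Gsmall}) and (\ref{Usmall}) to the profile $(\ell-\ell(y))/o_y$. Summing over $y$, we get
\[
\cV(U)\le L^C\eps^{1/45}\sum_yo_y^2,\qquad \cV(G)\le C\eps^{cs}\sum_yo_y^2 .
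\]
Each site of $\Gamma_y$ is joined to $y$ by a path of at most $2dR$ bonds in $\Gamma_y$, and each bond lies in $\Gamma_y$ for at most $(4R+1)^d$ sites $y$. Thus $\sum_yo_y^2\le L^C\cE(\ell)$.

Finally, $U$ and $G$ are finite sums of square integrable terms, and $\EE G=0$ because $G$ is a time derivative and $\PP$ is invariant. Lemma \ref{l.gibbs}(ii) gives $\EE G^2\le2\cV(G)$, which completes the proof of part (i).
\end{proof}

\section{Applications to heat transport}

We end with three consequences of Theorems \ref{t.main}--\ref{t.noise}, and with the questions that they leave open.

\medskip
{\bf 1. The Green--Kubo formula.} Let $\ell(x)=x_1$, so that $\cE(\ell)\le|\Lambda|$. Then $J=\{H_\ell,H\}$ is the total energy current in the first direction. The Green--Kubo conductivity at time $t$ (see \cite{BLR}) is
\[
\kappa(t)=\limsup_{\Lambda\uparrow\Z^d}\frac1{2T^2t|\Lambda|}\,\EE\Bigl(\int_0^tJ(t')\,dt'\Bigr)^2 .
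\]
For all three Hamiltonian lattices and every $d$, Theorem \ref{t.main} gives
\[
\kappa(t)\le\frac1{T^2t},\qquad 0<t\le t_* .
\]
In particular, $\kappa(\eps^{-n})=O(\eps^n)$ for every $n$, and $\kappa(t_*)\le T^{-2}\exp(-|\log\eps|^\alpha)$. Letting $t\to\infty$ in (\ref{main}) bounds the ballistic part of the transport: $\limsup_{t\to\infty}\kappa(t)/t\le(2T^2t_*^2)^{-1}$.

For the dKG and rotor lattices with flips of rate $\gamma\ge t_*^{-1}$, Theorem \ref{t.noise} bounds the conductivity at infinite time:
\[
\limsup_{t\to\infty}\kappa(t)\le\gamma/T^2 .
\]
Thus the conductivity is at most of the order of the noise, down to $\gamma=\exp(-|\log\eps|^\alpha)$.

\medskip
{\bf 2. High temperature.} Fix $\mu\ge0$ and any coupling $\eps>0$ in (\ref{dKG}), and let $T\to\infty$. By (\ref{scaling}), case (A) applies. For every $\alpha<3/2$, Theorem \ref{t.site} shows that a given oscillator keeps its energy, which is of order $T$, to within $O(T^{3/4})$ for all $|t|\le\exp((\log T)^\alpha)$. This holds with probability $1-O(T^{-1/100})$, uniformly in the volume. Simulations of the quartic chain have been fitted by a conductivity that decays as a power of $T$ \cite{AK}. By item 1, the Green--Kubo conductivity at the time $\exp((\log T)^\alpha)$, with $1<\alpha<3/2$, decays faster than every power of $T$.

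\medskip
{\bf 3. Correlation times.} Taking for $\ell$ the indicator of one site, we obtain
\[
\mathrm{Cov}\bigl(e_x(t),e_x(0)\bigr)\ge\Var e_x-d\,\bigl(\eps^{1/50}+t^2/t_*^2\bigr).
\]
Every local energy is therefore an adiabatic invariant in the thermodynamic limit, in the sense of \cite{Car,CM}, at any fixed temperature.

\medskip
{\bf 4. Open questions.} We do not prove that the conductivity of the purely Hamiltonian lattice is finite at infinite time, and we do not expect localization to last forever. We also do not claim that $t_*$ is optimal. The restriction $\alpha<2$ arises because we can handle only $o(|\log\eps|)$ independent resonances in one place, and each of them has a probability that is a power of $\eps$. For a disordered dNLS chain, the heuristic theory of Basko \cite{Bas} predicts that the logarithm of the conductivity is cubic in the logarithms of the small parameters. The restriction $\alpha<3/2$ in case (A) comes only from the determinant bound in Lemma \ref{l.width}.

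\end{document}
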